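\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IL}{\mathbb{L}}
\newcommand{\IU}{\mathbb{U}}
\newcommand{\Zp}{\IZ_{(p)}}
\newcommand{\Gm}{\widehat{\mathbb{G}}_m}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\frakF}{\mathfrak{F}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Mt}{\widetilde{\mathrm{M}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSpin}{GSpin}
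\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\res}{res}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}

\begin{document}

\title[Singular Weight and Complex Cobordism]{Orthogonal Modular Forms below the Singular Weight and Complex Cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the singular weight bound for modular forms on $O(2,l)$ in every characteristic of good reduction: a form of weight less than $\frac l2-1$ has constant Fourier expansion, and a form of weight $\frac l2-1$ is supported on isotropic vectors. We then determine all forms below the singular weight modulo prime powers. If they are allowed to depend on a coordinate of the formal Brauer group, they are exactly the elements of the complex cobordism ring. Consequently the torsion in the first cohomology of the line bundles of modular forms is, in this range, the first line of the Adams--Novikov spectral sequence. The Eisenstein series of singular weight shows that the range is optimal.
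\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The weights of holomorphic modular forms for an even lattice $L$ of signature $(2,l)$ have a gap. There are no non-zero forms between weight $0$ and the singular weight $\frac l2-1$, and the Fourier expansion of a form of singular weight is supported on isotropic vectors, see \cite{Bor95}. The forms at the end of the gap have been studied in detail. Kiefer \cite{Kiefer} obtains such forms as residues of Eisenstein series, M\"uller and Scheithauer \cite{MS} investigate the whole space for unimodular lattices, and Borcherds products of singular weight are treated in \cite{WW1}, \cite{LW}.

These results concern complex coefficients. Orthogonal modular varieties have smooth integral models at the primes $p$ not dividing the discriminant and the level, so modular forms are also defined modulo $p^n$. Here the gap is no longer empty. The Hasse invariant has weight $p-1$, however large $l$ is. A non-zero form in the gap cannot lift to characteristic $0$, and therefore it produces torsion in coherent cohomology.

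In this paper we determine everything that lies in the gap. The answer depends neither on the lattice nor on the level, and it is given by objects from stable homotopy theory.

To state the results, assume that $l\geq 3$ and that $L$ has Witt rank $2$. The second condition is automatic for $l\geq5$. Let $p$ be a prime not dividing $|L'/L|$, where $p=2$ is allowed. Write $\IF=\overline{\IF}_p$, let $W$ be its ring of Witt vectors and put $W_n=W/p^nW$. For a congruence subgroup $\Gamma$ of level prime to $p$, let $S_\Gamma$ be the canonical model of $\Gamma\backslash\IH_l$ over $W$ and let $\omega$ be the line bundle of forms of weight $1$. For a $W$-module $R$ we set
$$\M_\kappa(\Gamma,R)=H^0(S_\Gamma,\omega^\kappa\otimes_WR).$$

\begin{thm}[see Theorem \ref{thm:bound}]\label{intro:bound}
Let $F\in\M_\kappa(\Gamma,R)$.
\begin{enumerate}[(i)]
\item If $\kappa<\frac l2-1$, then the Fourier expansion of $F$ is constant.
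\item If $\kappa=\frac l2-1$, then the Fourier expansion of $F$ is supported on isotropic vectors.
\end{enumerate}
\end{thm}

In particular there are no cusp forms of weight at most $\frac l2-1$ in characteristic $p$.

The $p$-adic completion of $S_\Gamma$ carries a one-dimensional formal group $\frakF$ with Lie algebra $\omega^{-1}$, the analogue of the formal Brauer group of a K3 surface (see Section \ref{sec:formal}). A modular form can thus be viewed as a function of a point of $S_\Gamma$ and an invariant differential on $\frakF$. Let $\Mt_\kappa(\Gamma,W_n)$ be the larger space of functions of weight $\kappa$ which depend on a point and a \emph{coordinate} on $\frakF$. The coefficients of the formal group law are such functions. Hence the Lazard ring $\IL=\bigoplus_\kappa\IL_\kappa$ maps to $\bigoplus_\kappa\Mt_\kappa(\Gamma,W_n)$. By Quillen's theorem $\IL_\kappa$ is the complex cobordism group $MU_{2\kappa}$. Our main result says that there are no other such functions below the singular weight.

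\begin{thm}[see Theorem \ref{thm:lazard}]\label{intro:lazard}
For all $\kappa<\frac l2-1$ and $n\geq1$ the natural map
$$MU_{2\kappa}\otimes W_n\to\Mt_\kappa(\Gamma,W_n)$$
is an isomorphism.
\end{thm}

For an $MU_*MU$-comodule $N$ write $\Ext^{s,t}(N)=\Ext^{s,t}_{MU_*MU}(MU_*,N)$. Then $\Ext^{s,t}(\IL)$ is the $E_2$-term of the Adams--Novikov spectral sequence for the stable homotopy groups of spheres. Theorem \ref{intro:lazard} identifies its cobar complex modulo $p^n$, in all weights below the singular weight, with a complex of orthogonal modular forms. This gives

\begin{thm}[see Theorem \ref{thm:anss}]\label{intro:anss}
For $\kappa<\frac l2-1$ the natural map
$$\Ext^{s,2\kappa}(\IL/p^n)\otimes W\to H^s(S_\Gamma,\omega^\kappa\otimes W_n)$$
is bijective for $s=0$ and injective for $s=1$. In particular, the only forms modulo $p$ of weight less than $\frac l2-1$ are the scalar multiples of the powers of the Hasse invariant.
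\end{thm}

\begin{cor}[see Corollary \ref{cor:torsion}]\label{intro:torsion}
Let $0<\kappa<\frac l2-1$. Then
$$H^1(S_\Gamma,\omega^\kappa)_{\mathrm{tors}}\simeq\Ext^{1,2\kappa}(\IL)\otimes W\simeq W/j_\kappa W,$$
where $j_\kappa=2$ for odd $\kappa$, $j_2=12$, and $j_\kappa$ is the denominator of $B_\kappa/2\kappa$ for even $\kappa\geq4$. Moreover, $\Ext^{2,2\kappa}(\IL)\otimes W$ embeds into $H^1(S_\Gamma,\omega^\kappa\otimes\IQ_p/\IZ_p)$.
\end{cor}

For even $\kappa\geq4$ the number $j_\kappa$ is the order of the image of the $J$-homomorphism in the stable stem $\pi^s_{2\kappa-1}$. The groups $\Ext^{2,*}(\IL)$ contain the $\beta$-family. For the lattice of polarized K3 surfaces of degree $2d$ we have $l=19$, and the corollary applies to $p\nmid 2d$ and $\kappa=1,\dots,8$, with $j_\kappa=2,12,2,240,2,504,2,480$.

The Eisenstein series of \cite{Kiefer} is what ends this correspondence.

\begin{prop}[see Proposition \ref{prop:sharp}]
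Let $L$ be unimodular and $\kappa=\frac l2-1$. Then the map $\Ext^{1,2\kappa}(\IL)\to H^1(S_\Gamma,\omega^\kappa)$ is zero. For every $p$ there are forms modulo $p$ of weight $\kappa$ and level prime to $p$ whose Fourier expansion is not constant.
\end{prop}

We comment on related work and on the proofs. Over $\IC$ the singular weight bound follows from the theta decomposition of Fourier--Jacobi coefficients. Singular Siegel modular forms modulo $p$ are studied by Weissauer \cite{Weissauer} and by B\"ocherer and Kikuta \cite{BK1}, \cite{BK2}, who also use theta decompositions. Wang and Williams \cite{WW2} consider complex orthogonal modular forms whose coefficients at vectors of norm prime to $p$ are divisible by $p$. Our proof of Theorem \ref{intro:bound} starts from the classical argument and has to deal with two new problems. Theta series could have common zeros at supersingular points, and there is no theta decomposition when $p$ divides the index. We solve the first problem by passing to eighth powers, and the second with a theorem of Katz \cite{Katz77}.

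Baker \cite{Baker} and Behrens \cite{Behrens} describe the first two lines of the Adams--Novikov $E_2$-term by congruences between elliptic modular forms subject to Hecke conditions. Lemma \ref{lem:curve} below is in the spirit of their work. In the orthogonal case no such conditions have to be imposed, because Theorem \ref{intro:bound} forces them. Formal Brauer groups are due to Artin and Mazur \cite{AM}, and Szymik \cite{Szymik} used them to construct cohomology theories.

Our arguments use a cusp and good reduction. We make no claim about compact modular varieties or primes dividing the level, and we do not know whether the map in Theorem \ref{intro:anss} is injective for $s\geq2$.

\section{Integral Orthogonal Modular Forms}\label{sec:forms}

We keep the assumptions of the introduction and fix an embedding $W\subseteq\IC$. For $x\in\Zp$ the number $e(x)=e^{2\pi ix}$ is a root of unity of order prime to $p$. It lies in $W$, and we use the same symbol for its reductions.

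The quadratic module $(L\otimes\Zp,Q)$ is self-dual of Witt rank $2$. Hence
$$L\otimes\Zp=U\oplus K,\qquad K=U\oplus D(-1),$$
where $U$ is the hyperbolic plane over $\Zp$ and $(D,Q_D)$ is a positive definite self-dual $\Zp$-lattice of rank $l-2$. We write $\lambda\in K$ as $(n,r,m)$ with $r\in D$ and $Q(\lambda)=nm-Q_D(r)$. By a \emph{lattice in} $K$ or $D$ we mean a finitely generated subgroup which spans it over $\Zp$. If one such lattice contains another, the index is prime to $p$.

Let $\IH_l=K\otimes\IR+iC$ be the tube domain. We use coordinates $Z=(\tau_1,z,\tau_2)$ such that $q^\lambda:=e((\lambda,Z))=q_1^n\,e((r,z))\,q_2^m$, where $q_i=e(\tau_i)$. The group $\calG=\SO^+(L\otimes\Zp)$ acts on $\IH_l$. It contains the translations $t_b$ for $b\in K$, the image of $\SL_2(\Zp)\times\SL_2(\Zp)$ acting on $U\oplus U$, and the group $\SO^+(K)$. The last group contains, for $x\in D$, the Eichler transformations
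\begin{align*}
E_x(n,r,m)&=(n+(r,x)+mQ_D(x),\ r+mx,\ m),\\
E'_x(n,r,m)&=(n,\ r+nx,\ m+(r,x)+nQ_D(x)).
\end{align*}

We now recall the properties of integral models that we need, see \cite{Kisin}, \cite{KM}, \cite{MP16} and \cite[Section 4]{AGHM}. Take a neat compact open subgroup of the finite adelic points of $\GSpin(L\otimes\IQ)$ whose factor at $p$ is the hyperspecial group defined by $L$. Its intersection with the rational points preserving $\IH_l$ has an image $\Gamma\subseteq\calG$. We call these groups \emph{small}. A small group contains $t_b$ and $E_x$ for all $b$ and $x$ in suitable lattices in $K$ and $D$.

\begin{enumerate}[(a)]
\item For small $\Gamma$ the quotient $\Gamma\backslash\IH_l$ has a smooth quasi-projective model $S_\Gamma$ over $W$, a connected component of the integral canonical model. The line bundle $\omega$ on it is ample. The group $\calG$ acts on the tower $(S_\Gamma,\omega)_\Gamma$ by prime-to-$p$ Hecke correspondences.

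\item There is a $\calG$-equivariant $F$-crystal $(H,\varphi)$ of rank $l+2$ on the tower. Its Hodge filtration satisfies $H/\Fil^1=\omega^{-1}$ and $\varphi(\Fil^1)\subseteq pH$. Indeed, $H$ is a local direct summand of the endomorphisms of the first cohomology of the Kuga--Satake abelian scheme, $\varphi$ is $p$ times conjugation by Frobenius, and $\Fil^1$ preserves the Hodge filtration of the abelian scheme.

\item For $N\geq3$ prime to $p$ let $Y(N)$ be the standard model of $\Gamma(N)\backslash\IH$ over $W$. For sufficiently divisible $N$ the map $(\tau_1,\tau_2)\mapsto(\tau_1,0,\tau_2)$ extends to a morphism
$$\iota:Y(N)\times Y(N)\to S_\Gamma.$$
The resulting map of towers is equivariant for $\SL_2(\Zp)\times\SL_2(\Zp)$. If $E_1,E_2$ are the two universal elliptic curves, then $\iota^*\omega=\omega\boxtimes\omega$ and
$$\iota^*H=\big(H^1(E_1)\otimes H^1(E_2)\big)\oplus(D\otimes\calO),$$
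where $D$ lies in $\Fil^1$ and $\varphi$ acts on it by $p$.
\end{enumerate}

More generally, we allow $\Gamma$ to be any subgroup of $\calG$ containing a small group $\Gamma'$ as a normal subgroup of finite index. Then $S_\Gamma$ is the quotient stack of $S_{\Gamma'}$ by $\Gamma/\Gamma'$. Examples are $\SO^+(L)$ and its discriminant kernel.

\begin{defn}
For a $W$-module $R$ and $\kappa\in\IZ$ we call $\M_\kappa(\Gamma,R)=H^0(S_\Gamma,\omega^\kappa\otimes R)$ the space of \emph{modular forms of weight $\kappa$ over $R$}. We write $\M_\kappa(R)$ for the union over all $\Gamma$, and $F\mapsto F|g$ for the action of $\calG$ on this union.
\end{defn}

We use the $q$-expansion principle in the following form.

\begin{prop}[{\cite[Theorems 1 and 2]{MP19}, \cite[Sections 4 and 8]{HM}}]\label{prop:qexp}
For small $\Gamma$ the special fibre of $S_\Gamma$ is irreducible. Every $F\in\M_\kappa(\Gamma,R)$ has an expansion
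$$\sum_{\lambda\in K_\Gamma\cap\overline C}a_F(\lambda)q^\lambda,\qquad a_F(\lambda)\in R,$$
where $K_\Gamma$ is a lattice in $K$. The expansion determines $F$, is functorial in $R$, and is multiplicative if $R$ is a $W$-algebra. For $R=\IC$ it is the Fourier expansion with respect to a constant multiple of the standard trivialization of $\omega$ on $\IH_l$.
\end{prop}

The expansion is obtained by completing a smooth toroidal compactification at a point above the cusp. The condition $\lambda\in\overline C$ is the Koecher principle. It follows over any $R$ from the description of the boundary charts, as in \cite[Chapter V, Section 1]{FC}.

We normalize the constant in Proposition \ref{prop:qexp} as follows. Put
$$\res(F)=\sum_{n,m}\Big(\sum_ra_F(n,r,m)\Big)q_1^nq_2^m,$$
where the inner sums are finite. Over $\IC$ the expansion of $\iota^*F$ at the pair of Tate curves is $c^\kappa\res(F)$ for a constant $c\in\IC^\times$. For all large $\kappa$ there is a form $P$ of weight $\kappa$ over $W$ with $\iota^*P\not\equiv0\bmod p$, and hence $c^{-\kappa}\in W$. By linear independence of characters we have $\res(P|t_b)\not\equiv0\bmod p$ for some $b$, and hence $c^\kappa\in W$. Thus $c\in W^\times$, and we rescale so that $c=1$.

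Let $\calR$ be the union of the rings $\IF[[q^{1/N}]]$ for $p\nmid N$. We denote by $\calM_\kappa\subseteq\calR$ the space of $q$-expansions of elliptic modular forms over $\IF$ in the sense of \cite{Katz73} which have weight $\kappa$ and level prime to $p$ and are holomorphic at all cusps. It vanishes for $\kappa<0$, consists of the constants for $\kappa=0$, and is stable under $q\mapsto q^{1/N}$ for $p\nmid N$.

\begin{lem}\label{lem:rules}
Let $F\in\M_\kappa(W_n)$.
\begin{enumerate}[(i)]
\item For $b\in K$ and $\gamma\in\SO^+(K)$ we have $a_{F|t_b}(\lambda)=e((\lambda,b))a_F(\lambda)$ and $a_{F|\gamma}(\lambda)=a_F(\gamma\lambda)$.
\item The expansion of $\iota^*F$ is $\res(F)$.
\item If $F\in\M_\kappa(\IF)$, then for all $m$ and all $b\in D$
$$\sum_{n,r}a_F(n,r,m)e((r,b))q^n\in\calM_\kappa.$$
\end{enumerate}
\end{lem}

\begin{proof}
Parts (i) and (ii) hold over $\IC$ and therefore over $W$. Since $\omega$ is ample, there is a form $P$ over $W$ whose non-vanishing locus is affine and meets the image of $\iota$ in the special fibre. Then $FP^j$ lifts to $W$ for large $j$, so (i) and (ii) hold for $P^j$ and for $FP^j$. Both assertions are multiplicative. The expansion of $P$ and the series $\res(P)$ are non-zero modulo $p$, hence they are not zero divisors and can be cancelled.

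For (iii) we may assume $b=0$ by (i). The coefficient of $q_2^m$ in $\iota^*F$ is a section of $\omega^\kappa$ over $Y(N)_\IF$ with the stated expansion. Its expansions at the other cusps arise in the same way from $F|(\gamma,1)$ with $\gamma\in\SL_2(\IZ)$. They contain no negative powers of $q$ by Proposition \ref{prop:qexp}.
\end{proof}

\section{Theta Series Modulo $p$}

This section contains two lemmas on elliptic modular forms. We write $A$ for the elliptic Hasse invariant, which has weight $p-1$ and expansion $1$.

\begin{lem}\label{lem:root}
If $f\in\calR$ and $f^p\in\calM_\kappa$, then $f\in\calM_\kappa$.
\end{lem}

\begin{proof}
We may assume $\kappa\geq0$. By \cite{Katz77}, which holds for every $p$, a form of weight $\kappa$ annihilated by $q\frac{\mathrm d}{\mathrm dq}$ equals $A^ig^p$. Here $0\leq i<p$, $\kappa+i\equiv0\bmod p$, and $g$ is a holomorphic form. Applied to $f^p$ this shows that $g$ has expansion $f$. The form $A^{(\kappa+i)/p}g$ has weight $\kappa$ and the same expansion.
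\end{proof}

Let $\Lambda$ be a free $\IZ$-module of rank $d\geq1$ with a positive definite quadratic form $Q_\Lambda:\Lambda\to\Zp$ such that $\Lambda\otimes\Zp$ is self-dual. For a function $\phi:\Lambda\to\IF$ put
$$\theta_\phi=\sum_{r\in\Lambda}\phi(r)q^{Q_\Lambda(r)}\in\calR.$$
We call $\phi$ \emph{periodic} if it factors through $\Lambda/N\Lambda$ for some $N$ prime to $p$. The periodic functions are the linear combinations of the characters $\Lambda\to\IF^\times$.

\begin{lem}\label{lem:theta}
Let $h\in\calR$ and assume that $h\theta_\chi\in\calM_\kappa$ for all characters $\chi:\Lambda\to\IF^\times$. If $\kappa<\frac d2$, then $h=0$. If $\kappa=\frac d2$, then $h$ is constant.
\end{lem}

\begin{proof}
We first give two theta series of periodic functions on $E_8$ which have no common zero in characteristic $p$. The constant function gives $E_4$, which does not vanish at any cusp. For odd $p$ we use the sublattice $A_1^8\subseteq E_8$ of index $16$ and put
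$$u=\Big(\sum_{x\in\IZ}(-1)^xq^{x^2}\Big)^8=\frac{\eta(\tau)^{16}}{\eta(2\tau)^8}.$$
For $p=2$ we use the sublattice $A_2^4\subseteq E_8$ of index $9$ and put
$$u=\Big(\sum_{x,y\in\IZ}e\Big(\frac{x-y}3\Big)q^{x^2+xy+y^2}\Big)^4=\frac{\eta(\tau)^{12}}{\eta(3\tau)^4},$$
see \cite{BBG} for this identity. In both cases $u\in\calM_4$. We have $u^3=\Delta(\tau)^2/\Delta(2\tau)$ in the first case and $u^6=\Delta(\tau)^3/\Delta(3\tau)$ in the second. Hence $u$ has no zeros outside the cusps.

Taking products, we find $h^8\theta_\chi\in\calM_{8\kappa}$ for all characters $\chi$ of $\Lambda^8$. The same then holds for all periodic functions on $\Lambda^8$. For rational $a>0$ the form $\langle a,a,a,a\rangle$ is a sum of four squares over $\IQ$, so $\Lambda^8$ and $E_8^d$ are isometric over $\IQ$. Self-dual $\Zp$-lattices are maximal, and maximal $\Zp$-lattices in the same rational quadratic space are isometric, see \cite[91:2 and 101:7]{OM}. Therefore $\Lambda^8$ contains a copy of $NE_8^d$ for some $N$ prime to $p$, and the index is prime to $p$.

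Extending periodic functions on this sublattice by zero, we see that $g=h(q^{1/N^2})^8$ satisfies
$$gE_4^d\in\calM_{8\kappa}\quad\text{and}\quad gu^d\in\calM_{8\kappa}.$$
Thus $g$ is the expansion of a rational section of $\omega^{8\kappa-4d}$ on a compactified modular curve over $\IF$. The first relation shows that this section is regular at the cusps, and the second that it is regular elsewhere. So $g\in\calM_{8\kappa-4d}$, and both assertions follow.
\end{proof}

\section{The Singular Weight Bound}

\begin{thm}\label{thm:bound}
Let $R$ be a $W$-module and $F\in\M_\kappa(R)$.
\begin{enumerate}[(i)]
\item If $\kappa<\frac l2-1$, then $a_F(\lambda)=0$ for all $\lambda\neq0$.
\item If $\kappa=\frac l2-1$, then $a_F(\lambda)=0$ whenever $Q(\lambda)\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $X\subseteq K$ be the set of non-zero vectors in case (i) and the set of non-isotropic vectors in case (ii). It is stable under $\SO^+(K)$. Suppose that $a_F(\lambda_0)\neq0$ for some $\lambda_0\in X$.

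\emph{Step 1. We may assume that $R=\IF$ and that the support of $a_F$ is contained in $X$.}
The form $F$ is defined over a finitely generated submodule of $R$, which is a sum of copies of $W$ and of modules $W_n$. Since $W$ is $p$-adically separated, we may assume $R=W_n$. Let $K_1$ be a lattice in $K$ containing the support of $a_F$. If $N$ is a large power of a prime different from $p$, then $\lambda_0+NK_1\subseteq X$. The characteristic function of this coset in $K_1$ is a $W$-linear combination of characters $\lambda\mapsto e((\lambda,b))$ with $b\in K$. By Lemma \ref{lem:rules}, the corresponding combination of the forms $F|t_b$ is a non-zero form supported in $X$. Divide it by the largest possible power of $p$ and reduce modulo $p$.

\emph{Step 2. We remove powers of $p$ from the support.}
Let $j\geq0$ be maximal such that the support of $a_F$ lies in $p^jK$, and put
$$c(\lambda)=a_F(p^j\lambda)^{1/p^j}\qquad(\lambda\in K).$$
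The function $c$ is supported in $K_1\cap\overline C$, and $c(\lambda_1)\neq0$ for some $\lambda_1=(n_1,r_1,m_1)\in X$ outside $pK$.

We may replace $F$ by $F|\gamma$ for $\gamma\in\SO^+(K)$. If $p\mid m_1$, then the function $x\mapsto(r_1,x)+n_1Q_D(x)$ does not vanish identically on $D/pD$. For $p\mid n_1$ this follows from the self-duality of $D$, and for $p\nmid n_1$ the polarization of the function is non-zero. After applying a suitable $E'_x$ we may therefore assume that $m_1\in\Zp^\times$. After applying $E_{-r_1/m_1}$ we may also assume that $r_1=0$. Note that $m_1>0$.

For $b\in D$ consider
$$f_b=\sum_{n,r}c(n,r,m_1)e((r,b))q^n.$$
Its $p^j$-th power is $\sum_{n,r}a_F(n,r,p^jm_1)e((r,b))q^n$, which lies in $\calM_\kappa$ by Lemma \ref{lem:rules}. Lemma \ref{lem:root} now gives $f_b\in\calM_\kappa$.

\emph{Step 3. We split off a theta series.}
Choose a lattice $D_0$ in $D$ such that $F$ is invariant under $E_x$ for $x\in D_0$. Let $\Lambda=m_1D_0$, with the quadratic form $Q_\Lambda=Q_D/m_1$. It is self-dual at $p$ because $m_1$ is a unit. The invariance of $F$ gives
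$$c(n+Q_\Lambda(r),r,m_1)=c(n,0,m_1)\qquad(r\in\Lambda).$$
All vectors $r$ occurring in the series $f_b$ lie in a lattice $D_1$ in $D$ containing $\Lambda$. Let $\chi$ be a character of $\Lambda$. Since $[D_1:\Lambda]$ is prime to $p$, the extension of $\chi$ by zero to $D_1$ is a linear combination of characters $r\mapsto e((r,b))$ with $b\in D$. The corresponding combination of the $f_b$ is
$$\sum_n\sum_{r\in\Lambda}c(n,r,m_1)\chi(r)q^n=h\theta_\chi,\qquad h=\sum_nc(n,0,m_1)q^n.$$
Hence Lemma \ref{lem:theta} applies to $h$, with $d=l-2$. The coefficient of $q^{n_1}$ in $h$ is non-zero. In case (i) this contradicts $h=0$. In case (ii) it gives $n_1=0$, so that $Q(\lambda_1)=0$, which contradicts $\lambda_1\in X$.
\end{proof}

\section{The Formal Brauer Group}\label{sec:formal}

For general $l$ there is no family of K3 surfaces over $S_\Gamma$, so we construct the formal group from the crystal $H$. Formulas for logarithms of the kind used below go back to Stienstra \cite{Stienstra}, see also \cite{Vlasenko}. We need Hazewinkel's functional equation lemma.

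\begin{lem}[{\cite[Section 2.2]{Haz}}]\label{lem:haz}
Let $R$ be a $p$-torsion-free $\Zp$-algebra with a Frobenius lift $\sigma$, and let $s_1,s_2,\ldots\in p^{-1}R$. Say that $f\in TR[\frac1p][[T]]$ has \emph{type} $(s_i)$ if
$$f(T)-\sum_{i\geq1}s_i\,(\sigma^if)(T^{p^i})\in R[[T]].$$
If $f$ and $g$ have type $(s_i)$ and $f'(0)\in R^\times$, then $f^{-1}(f(T_1)+f(T_2))$ and $f^{-1}(g(T))$ have coefficients in $R$.
\end{lem}

Let $X$ be a smooth $p$-adic formal scheme over $W$ with irreducible special fibre. Let $(H,\varphi)$ be an $F$-crystal on $X$ and let $\varepsilon:H\to\calL$ be a surjection onto a line bundle with $\varphi(\ker\varepsilon)\subseteq pH$. Then $\varphi$ induces a map $\calL^p/p\to\calL/p$. We assume that the \emph{ordinary locus}, where this map is an isomorphism, is not empty. Over the ordinary locus $H$ has a unit root subcrystal, which $\varepsilon$ maps isomorphically onto $\calL$, see \cite[Section 4]{KatzDwork}. This subcrystal equals $\IU\otimes\calO$ for an \'etale $\IZ_p$-local system $\IU$ of rank one whose sections are fixed by $\varphi$. Thus $\Gm\otimes\IU$ is a formal group over the ordinary locus, and $\varepsilon$ identifies its Lie algebra with $\calL$.

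\begin{prop}\label{prop:formal}
The formal group $\Gm\otimes\IU$, together with the identification of its Lie algebra with $\calL$, extends to a one-dimensional formal group over $X$. The extension is unique up to unique isomorphism.
\end{prop}

\begin{proof}
Let $\Spf R\subseteq X$ be a small non-empty affine open set and let $\sigma$ be a Frobenius lift on $R$. Let $R'$ be the $p$-adic completion of the ring of functions on the pro-\'etale cover of the ordinary locus of $\Spf R$ which trivializes $\IU$. Then $\sigma$ extends to $R'$. The map $R/p\to R'/p$ is injective, and so $R[\frac1p]\cap R'=R$.

Between two formal group laws over $R$ there is a unique isomorphism over $R[\frac1p]$ with a prescribed derivative. If it is defined over $R'$, then it is defined over $R$. This proves uniqueness, and it suffices to construct the extension over $R$.

Choose $e_0\in H$ such that $\varepsilon(e_0)$ generates $\calL$, and use this generator to identify $\calL$ with $R$. Let $\pi(x)=x-\varepsilon(x)e_0$ be the projection onto $\ker\varepsilon$. Then $\varphi\pi(H)\subseteq pH$, and hence
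$$c_i:=\varepsilon\big((\varphi\pi)^{i-1}\varphi e_0\big)\in p^{i-1}R.$$
For $x\in H\otimes R'$ we iterate the identity $\varphi x=\sigma(\varepsilon(x))\varphi e_0+\varphi\pi x$ and obtain
$$\varepsilon(\varphi^nx)=\sum_{i=1}^nc_i\,\sigma^i\big(\varepsilon(\varphi^{n-i}x)\big)+\varepsilon\big((\varphi\pi)^nx\big).$$
The last term is divisible by $p^n$. This means that
$$f_x(T)=\sum_{n\geq0}\varepsilon(\varphi^nx)\frac{T^{p^n}}{p^n}$$
has type $(c_i/p^i)$. By Lemma \ref{lem:haz} the series $f_{e_0}$ is the logarithm of a formal group law over $R$.

If $x\in H\otimes R'$ is a generator of $\IU$, then $f_x(T)=\varepsilon(x)\sum_nT^{p^n}/p^n$. This is $\varepsilon(x)$ times the logarithm of the Artin--Hasse exponential. By Lemma \ref{lem:haz} the series $f_{e_0}^{-1}\circ f_x$ has coefficients in $R'$. It therefore gives an isomorphism over $R'$ from $\Gm$ to our formal group, with derivative $\varepsilon(x)$, as required.
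\end{proof}

By uniqueness, the construction commutes with pullback along morphisms whose image meets the ordinary locus. For the universal elliptic curve $E$ over $Y(N)$ and the map $H^1(E)\to H^1(E,\calO)$ it gives the formal Picard group of $E$, see \cite[Sections 3 and 4]{KatzST}. We identify this group with $\widehat E$.

\begin{defn}
The \emph{formal Brauer group} $\frakF$ on the $p$-adic completion of $S_\Gamma$ is the formal group attached to $H\to H/\Fil^1=\omega^{-1}$.
\end{defn}

The ordinary locus is not empty, since by (c) it contains the image under $\iota$ of a pair of ordinary elliptic curves. The formal group $\frakF$ is $\calG$-equivariant, so it is defined for all $\Gamma$.

Fix a compatible system $y$ of $W$-points of the curves $Y(N)$ with ordinary reduction, and put
$$\jmath=\iota(\,\cdot\,,y):Y(N)\to S_\Gamma.$$
This map of towers is equivariant for $\SL_2(\Zp)\times\{1\}$.

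\begin{lem}\label{lem:restrict}
There is an equivariant isomorphism $\jmath^*\frakF\simeq\widehat E$. For $\kappa<\frac l2-1$ the map $\jmath^*$ is injective on $\M_\kappa(\IF)$.
\end{lem}

\begin{proof}
By (c), the local system attached to $\jmath^*H$ is the tensor product of those attached to $H^1(E)$ and $H^1(E_y)$. Moreover $\jmath^*\omega^{-1}=H^1(E,\calO)\otimes H^1(E_y,\calO)$. A generator of the second local system trivializes the second factor in both products. The first assertion now follows from the uniqueness in Proposition \ref{prop:formal}.

A non-zero $F\in\M_\kappa(\IF)$ has a constant expansion $c\neq0$ by Theorem \ref{thm:bound}. Lemma \ref{lem:rules} shows that $\kappa\geq0$ and $(\iota^*F)^{p-1}=c^{p-1}(A\boxtimes A)^\kappa$. Since $y$ is ordinary, $\jmath^*F\neq0$.
\end{proof}

\section{Modular Forms with a Coordinate}

Let $\widetilde S_{\Gamma,n}\to S_\Gamma\otimes W_n$ be the affine morphism which classifies coordinates $t$ on $\frakF$. A function $f$ on $\widetilde S_{\Gamma,n}$ has \emph{weight} $\kappa$ if $f(ct)=c^{-\kappa}f(t)$ for all units $c$. We write $\calA_\kappa$ for the quasi-coherent sheaf on $S_\Gamma\otimes W_n$ formed by these functions.

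\begin{defn}
We call $\Mt_\kappa(\Gamma,W_n)=H^0(S_\Gamma\otimes W_n,\calA_\kappa)$ the space of \emph{modular forms with a coordinate} of weight $\kappa$. We write $\Mt_\kappa(W_n)$ for the union over all $\Gamma$.
\end{defn}

A modular form $F$ gives the element $t\mapsto F/(\mathrm dt)^\kappa$ of this space. The coefficient of $T_1^iT_2^j$ in the formal group law of $(\frakF,t)$ has weight $i+j-1$. We thus obtain maps
$$\IL_\kappa\otimes W_n\to\Mt_\kappa(\Gamma,W_n),$$
whose images consist of $\calG$-invariant elements.

\begin{lem}\label{lem:filtration}
The sheaf $\calA_\kappa$ has an exhaustive filtration $0=\calA_\kappa^{-1}\subseteq\calA_\kappa^0\subseteq\calA_\kappa^1\subseteq\cdots$ such that $\calA_\kappa^d/\calA_\kappa^{d-1}$ is a direct sum of copies of $\omega^{\kappa-d}$, indexed by the partitions of $d$. The filtration and these identifications are compatible with pullbacks and with isomorphisms of formal groups.
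\end{lem}

\begin{proof}
Choose a coordinate $x$ over an open set. Every coordinate can be written uniquely as $t=u^{-1}(x+c_1x^2+c_2x^3+\cdots)$, so that $\calA_\kappa=u^\kappa\calO[c_1,c_2,\dots]$. Give $c_i$ degree $i$ and filter by degree. If $x'$ is a second coordinate and $x=d_0x'+d_1x'^2+\cdots$, then $u'=u/d_0$, and $c_i'-d_0^ic_i$ is an $\calO$-linear combination of $1,c_1,\dots,c_{i-1}$. Hence the filtration does not depend on $x$. For a monomial $c^I$ of degree $d$, the class of $u^\kappa c^I$ changes by the factor $d_0^{d-\kappa}$, and so does $(\mathrm dx)^{\kappa-d}$.
\end{proof}

\begin{lem}\label{lem:invariant}
Let $\kappa<\frac l2-1$. Then the translations $t_b$, $b\in K$, act trivially on $\Mt_\kappa(\IF)$, and $\jmath^*$ is injective on $\Mt_\kappa(\IF)$.
\end{lem}

\begin{proof}
Let $f\in\Mt_\kappa(\IF)$ be non-zero. By quasi-compactness there is a smallest $d$ such that $f$ is a section of $\calA_\kappa^d$. Its image in $\calA_\kappa^d/\calA_\kappa^{d-1}$ is a non-zero tuple of modular forms of weight $\kappa-d$. By Lemma \ref{lem:restrict} we have $\jmath^*f\neq0$.

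By Theorem \ref{thm:bound} the translations act trivially on the sections of all graded pieces. Hence $(t_b-1)^{d+1}$ annihilates $f$, and $f$ is fixed by $t_b^{p^a}$ as soon as $p^a>d$. On the other hand $f$ is invariant under a small group, so it is fixed by $t_b^N$ for some $N$ prime to $p$. Therefore it is fixed by $t_b$.
\end{proof}

It remains to solve the corresponding problem on the modular curve. We use the following results of Lazard, see \cite{Lazard} and \cite[Appendix A2]{Ravenel}. The ring $\IL_\IF=\IL\otimes\IF$ is a polynomial ring, and the coefficients $v_1,v_2$ of $T^p$ and $T^{p^2}$ in the $p$-series can be taken among its generators. Over $\IF$ two formal group laws of the same height are isomorphic. Finally, let $G$ be the $\IF$-scheme of coordinates on $\Gm$. Then $G\to\Spec\IL_\IF[v_1^{-1}]$ is a pro-\'etale torsor under $\operatorname{Aut}(\Gm)=\IZ_p^\times$, so that
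\begin{equation}\label{eq:height1}
\calO(G)^{\IZ_p^\times}=\IL_\IF[v_1^{-1}].
\end{equation}

\begin{lem}\label{lem:curve}
Let $\widetilde Y(N)$ be the scheme of coordinates on $\widehat E$ over $Y(N)_\IF$. Then $\IL_\IF$ maps isomorphically onto the ring of those functions on the tower $(\widetilde Y(N))_N$ which are invariant under $\tau\mapsto\tau+b$ for all $b\in\Zp$.
\end{lem}

\begin{proof}
Let $\Ig(N)$ be the $\IZ_p^\times$-torsor of isomorphisms $\widehat E\simeq\Gm$ over the ordinary locus of $Y(N)_\IF$. The pullback of $\widetilde Y(N)$ to $\Ig(N)$ is $\Ig(N)\times G$. A function $f$ on $\widetilde Y(N)$ thus gives a $\IZ_p^\times$-invariant element of $\calO(\Ig(N))\otimes\calO(G)$, and this element determines $f$. For $f$ coming from $\IL_\IF$ we obtain its image in $\calO(G)$. So the map from $\IL_\IF$ is injective by \eqref{eq:height1}.

By Igusa's theorem \cite[Section 4.3]{Katz73} the scheme $\Ig(N)$ is irreducible. Evaluation at the Tate curve with its canonical isomorphism $\widehat E\simeq\Gm$ therefore embeds $\calO(\Ig(N))$ into $\IF((q^{1/N}))$. The translation by $b$ preserves the canonical isomorphism and acts by $q^x\mapsto e(bx)q^x$. If $f$ is invariant under all translations, it follows that $f$ lies in $\calO(G)$. By \eqref{eq:height1} it lies in $\IL_\IF[v_1^{-1}]$.

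Write $v_1^mf=x$ with $x\in\IL_\IF$ and $m\geq0$ minimal. By density this equation holds on all of $\widetilde Y(N)$. Suppose that $m>0$. Then $x$ vanishes on the formal group law of a supersingular elliptic curve with respect to any coordinate, that is, on all formal group laws of height $2$ over $\IF$. So $v_2x$ vanishes at all $\IF$-points of the polynomial ring $\IL_\IF/(v_1)$. Hence $v_1$ divides $x$, which contradicts the minimality of $m$.
\end{proof}

\begin{thm}\label{thm:lazard}
For $\kappa<\frac l2-1$ and all $\Gamma$ and $n$, the map $\IL_\kappa\otimes W_n\to\Mt_\kappa(\Gamma,W_n)$ is an isomorphism.
\end{thm}

\begin{proof}
First let $n=1$. Injectivity follows by applying $\jmath^*$ and using Lemmas \ref{lem:restrict} and \ref{lem:curve}. Let $f\in\Mt_\kappa(\Gamma,\IF)$. By Lemma \ref{lem:invariant} the function $\jmath^*f$ is invariant under all translations. By Lemma \ref{lem:curve} it comes from some $x\in\IL_\IF$, which necessarily has weight $\kappa$. Then $\jmath^*(f-x)=0$, and Lemma \ref{lem:invariant} gives $f=x$.

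For $n>1$ we use that $\widetilde S_{\Gamma,n}$ is flat over $W_n$. This gives an exact sequence
$$0\to\Mt_\kappa(\Gamma,W_{n-1})\xrightarrow{\ p\ }\Mt_\kappa(\Gamma,W_n)\to\Mt_\kappa(\Gamma,\IF).$$
It receives a map from the short exact sequence $0\to\IL_\kappa\otimes W_{n-1}\to\IL_\kappa\otimes W_n\to\IL_\kappa\otimes\IF\to0$. By induction the two outer maps are bijective, and hence so is the middle one.
\end{proof}

\section{Coherent Cohomology}

Let $B=\IZ[b_1,b_2,\dots]$ be the Hopf algebra of the group of power series $T+b_1T^2+b_2T^3+\cdots$, where $b_i$ has weight $i$. This group acts on formal group laws, so $\IL$ is a graded $B$-comodule. By the theorems of Quillen, Landweber and Novikov we have $MU_*=\IL$ and $MU_*MU=\IL\otimes B$. Thus $\Ext^{s,2\kappa}(\IL/p^n)$ is the cohomology of the weight $\kappa$ part of the cobar complex $\IL/p^n\otimes B^{\otimes\bullet}$, see \cite[Section 4.1]{Ravenel}.

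The same group acts on coordinates. Hence $\calA=\bigoplus_\kappa\calA_\kappa$ is a sheaf of graded $B$-comodules, and $\IL\to\calA$ is a map of comodules. Locally $\calA$ is the cofree comodule $\calO[u^{\pm1}]\otimes B$, and its invariants are $\bigoplus_\kappa\omega^\kappa$. Therefore the weight $\kappa$ part
$$\calC_\kappa^s=\bigoplus_{j\leq\kappa}\calA_j\otimes(B^{\otimes s})_{\kappa-j}$$
of the cobar complex of $\calA$ is a resolution of $\omega^\kappa\otimes W_n$. For all $\kappa$ and $s$ we obtain maps
\begin{equation}\label{eq:compare}
\Ext^{s,2\kappa}(\IL/p^n)\otimes W\to H^s\big(H^0(S_\Gamma,\calC_\kappa^\bullet)\big)\to H^s(S_\Gamma,\omega^\kappa\otimes W_n).
\end{equation}

\begin{thm}\label{thm:anss}
Let $\kappa<\frac l2-1$. The first map in \eqref{eq:compare} is an isomorphism for all $s$. The composite is bijective for $s=0$ and injective for $s=1$. In particular $\M_\kappa(\Gamma,\IF)$ is spanned by $v_1^{\kappa/(p-1)}$ if $\kappa$ is a non-negative multiple of $p-1$, and vanishes otherwise.
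\end{thm}

\begin{proof}
Only sheaves $\calA_j$ with $j\leq\kappa$ occur in $\calC^\bullet_\kappa$, and global sections commute with direct sums. By Theorem \ref{thm:lazard} the complex $H^0(S_\Gamma,\calC_\kappa^\bullet)$ is therefore the weight $\kappa$ part of $\IL\otimes W_n\otimes B^{\otimes\bullet}$. This proves the first assertion, since $W$ is flat over $\IZ$. For any resolution of a sheaf, the map from the cohomology of its global sections to sheaf cohomology is bijective in degree $0$ and injective in degree $1$. This proves the second assertion. The last one follows from $\Ext^{0,*}(\IL/p)=\IF_p[v_1]$, see \cite[Theorem 4.3.2]{Ravenel}.
\end{proof}

The form $v_1$ is the Hasse invariant of $\frakF$.

For $\kappa>0$ we have $\Ext^{0,2\kappa}(\IL)=0$. The connecting homomorphism thus identifies $\Ext^{0,2\kappa}(\IL/p^n)$ with the $p^n$-torsion of $\Ext^{1,2\kappa}(\IL)$. The latter group is cyclic of order $j_\kappa$, with $j_\kappa$ as in Corollary \ref{intro:torsion}, see \cite[Theorem 5.2.6]{Ravenel}. On $S_\Gamma$ we have the exact sequence
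\begin{equation}\label{eq:bockstein}
0\to\M_\kappa(\Gamma,W)/p^n\to\M_\kappa(\Gamma,W_n)\to H^1(S_\Gamma,\omega^\kappa)[p^n]\to0.
\end{equation}
Combining it with \eqref{eq:compare} for $s=0$ and large $n$, we get for every $\kappa>0$ a map
$$\alpha_\kappa:\Ext^{1,2\kappa}(\IL)\otimes W\to H^1(S_\Gamma,\omega^\kappa)_{\mathrm{tors}}.$$

\begin{cor}\label{cor:torsion}
Let $0<\kappa<\frac l2-1$. Then $\alpha_\kappa$ is an isomorphism, so that $H^1(S_\Gamma,\omega^\kappa)_{\mathrm{tors}}\simeq W/j_\kappa W$. Moreover there is a natural injection
$$\Ext^{2,2\kappa}(\IL)\otimes W\to H^1(S_\Gamma,\omega^\kappa\otimes\IQ_p/\IZ_p).$$
\end{cor}

\begin{proof}
The module $\M_\kappa(\Gamma,W)$ embeds into $\M_\kappa(\Gamma,\IC)=0$. So the first assertion follows from \eqref{eq:bockstein} and Theorem \ref{thm:anss}. For the second, take the direct limit over $n$ of the injections in Theorem \ref{thm:anss}. Since $\Ext^{s,*}(\IL\otimes\IQ)=0$ for $s>0$, the limit of the groups $\Ext^{1,2\kappa}(\IL/p^n)$ is $\Ext^{2,2\kappa}(\IL)\otimes\Zp$.
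\end{proof}

Finally we show that the bound on the weight cannot be improved.

\begin{prop}\label{prop:sharp}
Let $L$ be unimodular, $\Gamma\subseteq\SO^+(L)$ and $\kappa=\frac l2-1$. Then $\alpha_\kappa=0$ for every $p$. Moreover, $\M_\kappa(\IF)$ contains a form with non-constant expansion.
\end{prop}

\begin{proof}
Here $\kappa$ is a positive multiple of $4$. We may choose the splitting of Section \ref{sec:forms} over $\IZ$, and we write $K_\IZ=K\cap L$. By \cite[Theorem 14.3]{Bor98} the additive lift of the constant function is
$$\calE=-\frac{B_\kappa}{2\kappa}+\sum_{\substack{0\neq\lambda\in K_\IZ\cap\overline C\\Q(\lambda)=0}}\ \sum_{d\mid\lambda}d^{\kappa-1}q^\lambda\in\M_\kappa(\Gamma,\IC).$$
Up to a constant factor this is the residue at $s=1$ of the Eisenstein series in \cite{Kiefer}. A complex form with coefficients in $W$ is defined over $W$, by Proposition \ref{prop:qexp} applied to $R=\IC/W$. Hence $\calE|t_b-\calE\in\M_\kappa(W)$. For suitable $b\in K$ its reduction modulo $p$ has non-constant expansion.

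Let $p^n$ be the exact power of $p$ dividing $j_\kappa$. If $n=0$, the source of $\alpha_\kappa$ vanishes. Otherwise $p^n\calE\in\M_\kappa(\Gamma,W)$, and its expansion is congruent modulo $p^n$ to a constant in $W^\times$. Let $F\in\M_\kappa(\Gamma,W_n)$ be the image of an element of $\Ext^{0,2\kappa}(\IL/p^n)$. Then $F$ is invariant under all translations, so its expansion is constant by Lemma \ref{lem:rules}. It is therefore the reduction of a multiple of $p^n\calE$, and its image in $H^1(S_\Gamma,\omega^\kappa)$ vanishes by \eqref{eq:bockstein}.
\end{proof}

\end{document}
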